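\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\numberwithin{equation}{section}

\title{Quadratic Points on $X_0(N)$ for All $N$ Divisible by Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $N$ divisible by $4$, we show that $X_0(N)$ has a quadratic point that is neither a cusp nor a CM point if and only if $N\le 48$ and $N\ne 44$. The main step is to list the quadratic points on $X_0(4p)$ for every prime $p\ge 29$. It follows that a non-CM elliptic curve with full $2$-torsion over any quadratic field has irreducible mod $p$ representation for all $p\ge 11$.
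\end{abstract}

\maketitle

\section{Introduction}

The rational points on $X_0(N)$ are known for every $N$, thanks to Mazur \cite{Ma78} and Kenku \cite{Ken}. There is no such classification of quadratic points. Elliptic curves with complex multiplication (CM) supply non-cuspidal quadratic points for infinitely many $N$, and the \emph{quadratic isogenies conjecture} \cite{AKMNOV} predicts that for large $N$ they supply all of them.

Individual curves have been studied roughly in order of genus. Bruin and Najman \cite{BN} treated the hyperelliptic curves with finite Mordell--Weil group. Ozman and Siksek \cite{OS} found all quadratic points on the fifteen non-hyperelliptic curves of genus $3$, $4$, $5$ with finite Mordell--Weil group. Five of their levels are divisible by $4$, namely $44$, $52$, $56$, $64$, $72$. Box \cite{Box} completed genus at most $5$, Najman and Vukorepa \cite{NV} the bielliptic curves, and \cite{AKMNOV} genus at most $8$. Najman and Novak \cite{NN} have now completed the range $N\le 100$. Another line of work bounds the level after fixing or restricting the field \cite{Mo95,BNP,MJ}.

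Here we allow every quadratic field, and prove the conjecture, with the best possible bound, for all levels divisible by $4$.

\begin{mainthm}
Let $N$ be divisible by $4$. Then $X_0(N)$ has a quadratic point that is neither a cusp nor a CM point if and only if $N\le 48$ and $N\ne 44$.
\end{mainthm}

Since $X_0(4)$ has genus $0$, this cannot be reduced to a finite list of levels by degeneracy maps. One has to treat every curve $X_0(4p)$.

\begin{thm}\label{thm:4p}
For every prime $p\ge 29$, the non-cuspidal quadratic points on $X_0(4p)$ are the CM points in the table of Section~\ref{sec:table}.
\end{thm}

The proof of Theorem~\ref{thm:4p} needs no machine computation. To deduce the Main Theorem we also quote the published tables for sixteen levels up to $100$.

The Frey curve of the Fermat equation has full $2$-torsion, and level lowering requires its mod $p$ representation to be irreducible. The usual criteria, such as \cite{FS}, depend on the field and on semistability. Over quadratic fields both restrictions can now be dropped.

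\begin{cor}\label{cor:irr}
Let $E$ be a non-CM elliptic curve with full $2$-torsion over a quadratic field. Then its mod $p$ representation is irreducible for every prime $p\ge 11$. This fails for $p=7$.
\end{cor}

\subsection*{Our Approach}
Let $x$ be a quadratic point on $X_0(4p)$, with conjugate $x^\sigma$, and put $y=w_p(x^\sigma)$. Quotients of rank zero give equalities between abelian integrals at $x$ and at $y$, as in Siksek's symmetric Chabauty method \cite{Sik}. We use them to show that the underlying curve is isogenous to its conjugate. Its Legendre parameter then satisfies a unit equation that can be solved by hand.

Formal immersion arguments in the style of Mazur \cite{Ma78} and Kamienny \cite{Kam} exploit such equalities near the cusps. But there need be no prime at which both $x$ and $y$ reduce to cusps, so we must work at other points, uniformly in $p$. If $p\not\equiv1\pmod{12}$ we work $p$-adically with Gross vectors, adapting the method used for $X_0^+(p^r)$ by Parent \cite{Par} and by Bilu, Parent and Rebolledo \cite{BPR}. That method needs a small imaginary quadratic field in which $p$ is inert. If $p\equiv 1\pmod{12}$ we work $2$-adically instead. We write down a cusp form of level $2p$ which has rank zero, by a theorem of Borisov and Gunnells \cite{BG}, and whose zeros in the upper half-plane are all CM points. Knowing the zeros gives enough control of its integral, and the three subgroups of order $2$ give enough equations.

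\subsection*{What Remains Open}
We do not prove the full conjecture. For $N=2p$ the argument loses both the extra equations and the unit equation. For prime $N$ the conjecture includes the open problem of rational points on $X_0^+(N)$.

\section{Abelian Integrals and Forms of Rank Zero}

Until Section~\ref{sec:main}, $p\ge 29$ is prime and $K$ is a quadratic field with non-trivial automorphism $\sigma$. ``Isogenous'' means isogenous over $\overline\Q$. For a prime $r$, the valuation $v$ on $\C_r$ satisfies $v(r)=1$, and $\fm$ is its maximal ideal. We write $\omega$ for a primitive cube root of unity.

A cyclic $4$-isogeny factors as $E/C_1\to E\to E/C_2$. Thus $X_0(4p)$ classifies tuples $(E,C_1,C_2,C_3,C)$, where the $C_i$ are the three subgroups of order $2$ and $C$ has order $p$. The only automorphisms of such a tuple are $\pm1$. We fix a non-cuspidal point $x\in X_0(4p)(K)$. It is given by a curve
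\[
E:\ Y^2=X(X-1)(X-\lambda),\qquad \lambda\in K,\qquad
j=2^8\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2},
\]
and a Galois-stable subgroup $C$. Put
\[
x_0=(E,C)\in X_0(p)(K),\qquad x_i=(E,C_i,C)\in X_0(2p)(K)\quad(i=1,2,3).
\]
Let $y=w_p(x^\sigma)$, and define $y_0,\dots,y_3$ likewise. Anything proved about $x$ also applies to $y$.

Let $f$ be a weight $2$ cusp form on $\Gamma_0(M)$ with algebraic coefficients, viewed as a differential. After embedding $\overline\Q$ in $\C_r$, let $I_f(P)=\int_\infty^P f$ be the abelian integral, defined by the logarithm of the Jacobian. Abelian integrals are functorial and vanish on torsion classes. After pull-back to an open disc they are computed by termwise integration; see \cite[\S3]{KRZB}.

We say that $f$ has \emph{rank zero} if it is a linear combination of forms $g(d\tau)$, where each $g$ is a newform with $L(g,1)\neq0$. The abelian variety attached to such a $g$ has finitely many rational points \cite{KL}. Hence $I_f(P)+I_f(P^\sigma)=0$ for $P\in X_0(M)(K)$. Differences of cusps are torsion, so if $f$ has rank zero and $w_pf=\pm f$, then
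\begin{equation}\label{eq:basic}
I_f(P)=\mp I_f(w_pP^\sigma).
\end{equation}

\begin{lemma}\label{lem:exist}
There are newforms $f_-$ of level $p$ and $f_+$ of level $2p$, both of rank zero, with $w_pf_\pm=\pm f_\pm$.
\end{lemma}
\begin{proof}
The curves $X_0(p)$ and $X_0(2p)/w_p$ have positive genus, the second because $X_0(2p)$ has genus at least $2$ and is not hyperelliptic \cite{Ogg}. On each, the cusps $0$ and $\infty$ are distinct. By Abel's theorem, each carries a regular differential with non-zero complex integral along the imaginary axis. A newform of level $p$ with $L(g,1)\ne0$ has $w_p=-1$, as do its lifts to level $2p$. So on the second curve a newform of level $2p$ must contribute.
\end{proof}

\section{A Cusp Form of Level $2p$}\label{sec:form}

Consider the weight one forms on $\Gamma(3)$
\[
a(\tau)=\sum_{m,n\in\Z}q^{m^2+mn+n^2},\qquad c(\tau)=3\eta(3\tau)^3/\eta(\tau).
\]
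Their quotient $\mu=a/c$ is the parameter of the Hesse family, which is the universal elliptic curve with level $3$ structure over $\Z[1/3,\omega]$. We have
\begin{equation}\label{eq:jmu}
j=27\mu^3(\mu^3+8)^3/(\mu^3-1)^3.
\end{equation}
Put $z=2c(2\tau)/c(\tau)$ and $\phi=c(\tau)^2/6c(2\tau)$. The classical identities $a(\tau)+2a(2\tau)=c(\tau)^2/c(2\tau)$ and $a(\tau)-a(2\tau)=2c(2\tau)^2/c(\tau)$ (see \cite{BBG}) give
\begin{equation}\label{eq:ac}
a(\tau)=(z^3+2)\phi,\quad c(\tau)=3z\phi,\quad
a(2\tau)=\tfrac12(4-z^3)\phi,\quad c(2\tau)=\tfrac32z^2\phi .
\end{equation}
In particular
\begin{equation}\label{eq:cubic}
z^3-3\mu z+2=0 .
\end{equation}
So $z$ is a coordinate on the modular curve of $\Gamma(3)\cap\Gamma_0(2)$, and the three roots of \eqref{eq:cubic} correspond to the three subgroups of order $2$. The cusps are $\infty$ and the roots of
\[
D(z)=z(z^3+8)(z^3-1).
\]
Changes of level $3$ structure form a group $A_4$, generated by $z\mapsto\omega z$ and the involution $\iota(z)=(z+2)/(z-1)$. The quotient map to $X_0(2)$ is defined over $\Q$. The map $z\mapsto-2/z$ lifts $w_2$, and together with $A_4$ it generates a group $S_4$.

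For the rest of this section suppose $p\equiv1\pmod 3$. Define
\begin{equation}\label{eq:f}
f(\tau)=\Theta(\tau,2p\tau)-\Theta(2\tau,p\tau),\qquad
\Theta(\tau,\tau')=a(\tau)a(\tau')+2c(\tau)c(\tau').
\end{equation}

\begin{prop}\label{prop:f}
The form $f=6q+\cdots$ is a cusp form of rank zero on $\Gamma_0(2p)$, with $w_2f=f$ and $w_pf=-f$.
\end{prop}
\begin{proof}
The column vector $\mathbf a=(a,\sqrt2c)^t$ satisfies
\[
\mathbf a(\tau+1)=\begin{pmatrix}1&0\\0&\omega\end{pmatrix}\mathbf a(\tau),\qquad
\mathbf a(-1/\tau)=\frac{-i\tau}{\sqrt3}\begin{pmatrix}1&\sqrt2\\ \sqrt2&-1\end{pmatrix}\mathbf a(\tau).
\]
This defines an irreducible unitary representation $\rho$ of $\mathrm{SL}_2(\F_3)$, whose conjugate by $\mathrm{diag}(1,-1)$ is $\bar\rho$. Under $\Gamma_0(2p)$, the vector $\mathbf a(d\tau)$ therefore transforms by $\rho$ for $d=1,p$ and by $\bar\rho$ for $d=2,2p$. Since $\Theta(\tau,\tau')=\mathbf a(\tau)\cdot\mathbf a(\tau')$, both terms of $f$ are modular on $\Gamma_0(2p)$.

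The second transformation law shows that $w_{2p}$ negates both terms. We can represent $w_p$ by a matrix congruent to $1$ modulo $3$. This interchanges $\mathbf a(d\tau)$ and $\sqrt p\,\mathbf a(dp\tau)$ for $d=1,2$, so it interchanges the two terms. The signs follow. As $f$ vanishes at $\infty$, it vanishes at all four cusps.

By Schur orthogonality, $f/2$ is the average over $\Gamma_0(2p)$ of
\[
a(\tau)a(2p\tau)-a(2\tau)a(p\tau).
\]
Each factor is a weight one Eisenstein series of the shape $\text{const}+\sum_nq^n\sum_{k\mid n}\psi(k)$, with $\psi$ an odd function on $\Z/6p\Z$. The main theorem of \cite{BG} implies that a product of two such series is the sum of an Eisenstein series and a cusp form of rank zero on $\Gamma_1(6p)$. Hence $f$ is orthogonal to every $g(d\tau)\in S_2(\Gamma_0(2p))$ with $g$ a newform and $L(g,1)=0$.
\end{proof}

Let $\cY$ be the open modular curve of $\Gamma(3)\cap\Gamma_0(2p)$. It is finite \'etale over the $z$-line minus the cusps. Put $z'=z(p\tau)$; this is the parameter of $E/C$ with its induced structure. Substituting \eqref{eq:ac} in \eqref{eq:f}, the terms combine into a cube:
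\begin{equation}\label{eq:cube}
f=3\,\phi(\tau)\,\phi(p\tau)\,(z-z')^3 .
\end{equation}

\begin{lemma}\label{lem:zeros}
The differential $f$ vanishes at a point of $\cY$ if and only if the elliptic curve has an endomorphism $\alpha$ with kernel $C$ which is $\pm1$ on the $3$-torsion and preserves the subgroup of order $2$. The zero then has order $3$, and $dz'/dz$ takes the value $\kappa=(\alpha/\bar\alpha)^{\pm1}$ there.

Suppose further that $\xi$ is a local parameter on the $z$-line at this point, with $z=b_0+b_1\xi+b_2\xi^2+\cdots$ and $\xi(z')=\kappa\xi+O(\xi^3)$. Then $f$ is a constant multiple of $\xi^3(1+u_1\xi+\cdots)\,d\xi$, where
\begin{equation}\label{eq:u1}
u_1=(1+\kappa)\left(\frac{4b_2}{b_1}-\frac{b_1D'(b_0)}{2D(b_0)}\right).
\end{equation}
\end{lemma}
\begin{proof}
The form $\phi$ has no zeros in the upper half-plane, and the stated condition says that $z=z'$. Near such a point the correspondence is the M\"obius transformation attached to $\alpha$, whose derivative at its fixed point is $\kappa\ne1$. So the zero has order $3$.

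By \eqref{eq:ac}, $\phi$ vanishes only at $z=\infty$. Thus $\phi^2d\tau$ is a multiple of $dz/D(z)$, and the square of the differential $f$ is a multiple of
\begin{equation}\label{eq:square}
(z-z')^6\,\frac{dz\,dz'}{D(z)D(z')}.
\end{equation}
Expanding to first order gives \eqref{eq:u1}.
\end{proof}

\section{Reduction to the Cusps}

The next argument follows Mazur \cite{Ma78} and Momose \cite{Mo87}. Forms with $w_p=+1$ were used in this way for $\Q$-curves by Ellenberg \cite{Ell}.

\begin{prop}\label{prop:cusp}
There is no prime $r$ such that $E$ has potentially multiplicative reduction at every prime of $K$ above $r$.
\end{prop}
\begin{proof}
Suppose there is, and embed $\overline\Q$ in $\C_r$. Write $f_-=\sum a_nq^n$ and $F(q)=\sum a_nq^n/n$. Then $F(q)$ is the value of $I_{f_-}$ at $(\mathbb G_m/q^\Z,\mu_p)$. On the disc $v(q)>1/(r-1)$, the map $F$ is an isometry and $F(q)/q\equiv1\pmod\fm$. The same holds for the series attached to $f_+$.

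Exactly one of $x$, $w_px$ is a Tate curve with subgroup $\mu_p$. Its $2$-torsion is rational, so its parameter is $u^2$ with $u$ in the completion of $K$. Its quotients by the three subgroups of order $2$ have parameters $q_1,q_2,q_3$, equal to $u^4,u,-u$ in some order. Number them so that $q_1=u^4$. Define $u'$ and $q_i'$ from $y$ in the same way. Put $\eta=1$ if $w_p$ was needed for both or neither of $x,y$, and $\eta=-1$ otherwise. By \eqref{eq:basic},
\[
F(u^2)=\eta F(u'^2),\qquad F(q_i)=\eta F(q_i').
\]
If $r$ does not split then $\sigma$ is continuous, so $\eta=-1$ and $q_1'=u'^4$. Put $b=u'/u$.

\emph{Case 1: $q_1'=u'^4$ and $\eta=-1$.} For odd $r$ we get $b^2\equiv b^4\equiv-1\pmod\fm$, which is absurd. For $r=2$, the equation $F(u^4)-F(u'^4)=2F(u^4)$ gives $v(b^4-1)=1$. But then $v(b-1)\ge1/2$, which forces $v(b^4-1)\ge2$.

\emph{Case 2: $q_1'=u'^4$ and $\eta=1$.} Here $r$ splits, so $u^2$ and $u'^2$ have valuation at least $2$. Hence $u^2=u'^2$ and $x_1=y_1$. Now \eqref{eq:basic} gives $I_{f_+}(x_1)=0$, whereas this integral has valuation $v(u^2)$.

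\emph{Case 3: $q_1'=\pm u'$.} Again $r$ splits, so $v(u)=v(u')$. The equation $F(u^4)=\eta F(\pm u')$ is impossible unless $r=2$ and $v(u')=1$. This finishes the proof for odd $r$.

In the remaining case $b^2\equiv1\pmod8$, which forces $\eta=1$ and $u^2=u'^2$. Thus $x_0=y_0$, and $E$ is $p$-isogenous to $E^\sigma$. By the result for odd $r$, both $\lambda$ and $1-\lambda$ are units outside $2$. At the two primes above $2$, the Tate parameters of $E$ have valuations $2$ and $2p$, and different subgroups $C_i$ play the role of $\mu_2$. After renumbering the $C_i$ we therefore have
\[
\mathrm N(\lambda)=\pm2^5,\qquad \mathrm N(1-\lambda)=\pm2^{p+4}.
\]
The trace of $\lambda$ is $1+\mathrm N(\lambda)-\mathrm N(1-\lambda)$. So $K$ is real, and the conjugates of $j$ have absolute values $2^{2p+16}$ and $2^{2p+6}$, up to factors between $1/2$ and $2$. The corresponding points $\tau_1,\tau_2$ of the standard fundamental domain have imaginary parts between $p/5$ and $p/3$. A $p$-isogeny gives $\operatorname{Im}\tau_2=p\operatorname{Im}\tau_1/|m\tau_1+n|^2$, where $(m,n)$ is the bottom row of an integer matrix of determinant $p$. So either the imaginary parts have ratio $p^{\pm1}$, or their product is at most $p$. Both are impossible, as $p>25$.
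\end{proof}

\section{The Isogeny Character}

Let $\chi:G_K\to\F_p^\times$ give the action on $C$, and let $\theta$ be the mod $p$ cyclotomic character. We analyse $\chi$ as in \cite{Ma78,Mo95}, and restrict it to the ideles of $\Q$ to remove the dependence on $K$.

At each odd prime, $E$ has a semistable quadratic twist. So $\chi^2$ is unramified outside $2p$. At a prime above $2$ of potentially multiplicative reduction $\chi^2$ is also unramified. At one of potentially good reduction, inertia acts on $E[3]$ and $E[p]$ through a subgroup $\Phi$ of the automorphism group of the reduction. As $\Phi$ has order prime to $p$ and determinant $1$, the character $\chi$ is injective on it. Thus $\Phi$ is cyclic, of order dividing $4$ or $6$.

Let $\fp\mid p$ have ramification index $e_\fp$ and residue degree $f_\fp$. By Oort--Tate theory and the Tate curve, the isogeny character of the semistable twist restricts on inertia to the $k_\fp$-th power of the fundamental character of level one, with $0\le k_\fp\le e_\fp$. Both inequalities are strict exactly when the reduction is supersingular. Put $k=\sum f_\fp k_\fp\in\{0,1,2\}$.

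Let $\psi$ be the restriction to the ideles of $\Q$ of the idele class character $\chi$. Since $\Z_2^\times$ is a pro-$2$ group, $\psi^4\theta^{-4k}$ is unramified everywhere, hence trivial. So for each prime $r\ne p$,
\begin{equation}\label{eq:transfer}
\prod_{\fr\mid r}\chi(g_\fr)^4=r^{4k}\quad\text{in }\F_p,
\end{equation}
where $g_\fr$ is the image of $r$ under the local reciprocity map of $K_\fr$.

\begin{lemma}\label{lem:sig}
We have $k=1$. Thus either $p$ splits and $(k_\fp,k_{\bar\fp})=(1,0)$ for one choice of $\fp$, or $p$ ramifies and the reduction is supersingular. In the second case $p\equiv3\pmod4$.
\end{lemma}
\begin{proof}
Replacing $x$ by $w_px$ replaces $k$ by $2-k$, so suppose $k=0$ and take $r=3$. A curve over $\F_3$ with full $2$-torsion has trace $0$, and one over $\F_9$ has trace $t\in\{\pm2,\pm6\}$. By Proposition~\ref{prop:cusp}, the reduction is potentially good at some prime above $3$.

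If $3$ splits or ramifies, the left side of \eqref{eq:transfer} is $3^2$, $3^4$ or $3^6$, so $p\le13$. If $3$ is inert then $t\equiv\zeta+9/\zeta\pmod p$ with $\zeta^4=1$. So $t^2\equiv100$ or $-64$, and $p\le17$. Hence $k=1$. Finally, a supersingular curve over $\F_p$ with full $2$-torsion has $p+1$ points, so $4\mid p+1$.
\end{proof}

Embed $\overline\Q$ in $\C_2$ and choose a level $3$ structure on $E$. Let $\mu$ be the Hesse parameter, and let $z_i$ be the root of \eqref{eq:cubic} attached to $C_i$.

\begin{prop}\label{prop:types}
One of the following holds.
\begin{enumerate}
\item[(A)] $2$ splits, $v(j)=0$ at both primes above $2$, and the product of the two values $\chi(g_\fr)$ is $\pm2$.
\item[(B)] $2$ is inert, $v(\mu)>2/3$, and inertia acts on the $z_i$ through a subgroup of $A_4$ of order $3$. Both $\lambda$ and $1-\lambda$ are units at $2$.
\item[(C)] $2$ ramifies, $v(j)=6$, the $z_i$ have valuations $1/2,1/4,1/4$ in some order, and inertia acts on them through a subgroup of $A_4$ of order $2$.
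\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that the reduction is potentially supersingular, so that $v(\mu)>0$. Inertia fixes each $C_i$, so it acts on the $z_i$ through the image of $\Phi$ in $A_4$. Let $n\le3$ be the order of this image and $e$ the ramification index of $2$. Then $ne\,v(z_i)\in\Z$. If $n=3$, the local units have a quotient of order $3$, so $2$ is inert.

By \eqref{eq:cubic}, the least of the $v(z_i)$ is $\min(v(\mu)/2,1/3)$. It must therefore be $1/4$ with $n=e=2$, or $1/3$ with $n=3$. By \eqref{eq:jmu} the first alternative gives (C). In the second, $v(j)\ge8$, so $\lambda$ and $1-\lambda$ are units. The residue field is $\F_4$, so $2\mid\lambda^2-\lambda+1$. Thus $v(j)>8$ and $v(\mu)>2/3$, giving (B).

Now suppose the reduction is not potentially supersingular at any prime above $2$. If $2$ does not split, it is potentially ordinary by Proposition~\ref{prop:cusp}. Then $\alpha=\chi(g_\fr)$ satisfies $\alpha+4/\alpha\in\{\pm1,\pm3\}$. But $\alpha^4=16$ gives $\alpha+4/\alpha\in\{0,\pm4\}$, a contradiction.

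So $2$ splits. Call the two values $\alpha,\beta$, and put $t=\alpha+2/\alpha$ and $t'=\beta+2/\beta$. Each of $t^2,t'^2$ is $1$ in the ordinary case and $9$ in the multiplicative case. By \eqref{eq:transfer}, $\alpha\beta=2\zeta$ with $\zeta^4=1$. If $\zeta^2=-1$ then $t^2+t'^2=8$ in $\F_p$, which is impossible. So $\zeta=\pm1$ and $t^2=t'^2$. Proposition~\ref{prop:cusp} now gives (A).
\end{proof}

\section{Curves Isogenous to Their Conjugates}

\begin{prop}\label{prop:list}
If $E$ is isogenous to $E^\sigma$, then $x$ appears in the table of Section~\ref{sec:table}.
\end{prop}
\begin{proof}
The set of primes of potentially multiplicative reduction is stable under $\sigma$, so it is empty by Proposition~\ref{prop:cusp}. Thus $\lambda$ and $1-\lambda$ are units outside $2$. Let $m$ and $n$ be their norms, so that $\lambda^2-(1+m-n)\lambda+m=0$. When $v(\lambda)>0$ we have $v(j)=8-2v(\lambda)$. After renumbering the $C_i$, Proposition~\ref{prop:types} leaves the following possibilities.
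\[
\begin{array}{ccl}
\text{Type}&(|m|,|n|)&(1+m-n)^2-4m\\ \hline
\text{(A)}&(256,1)&7\cdot96^2,\quad 65\cdot32^2,\quad 4\cdot16385\\
\text{(A)}&(16,16)&-63,\quad 65,\quad 41\cdot5^2\\
\text{(B)}&(1,1)&-3,\quad 5\\
\text{(C)}&(4,1)&0,\quad 20,\quad 32
\end{array}
\]

Suppose the discriminant is positive. Since $16385=5\cdot29\cdot113$, no prime $p\geq 29$ with $p\equiv3\pmod4$ ramifies in $K$. So $p$ splits, by Lemma~\ref{lem:sig}. The character $\chi^{12}$ is unramified outside $\fp$, and agrees with $\theta^{12}$ on inertia at $\fp$. By class field theory, $\epsilon^{12}\equiv1\pmod\fp$ for every unit $\epsilon$ of $K$. In types (A) and (C) the same holds with exponent $4$.

For $\epsilon=(1+\sqrt5)/2$ the norm of $\epsilon^{12}-1$ is $-320$, which excludes $\Q(\sqrt5)$. For the other fields take
\[
\epsilon=1+\sqrt2,\quad 8+3\sqrt7,\quad 32+5\sqrt{41},\quad 8+\sqrt{65},\quad 128+\sqrt{16385}.
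\]
The norm of $\epsilon^4-1$ is $-(\epsilon+\epsilon^\sigma)^2(\epsilon-\epsilon^\sigma)^2$. In each case its prime factors are at most $5$ or ramify in $K$. This is a contradiction.

The discriminants $-3$, $0$, $-63$ give $j=0$, $1728$, $-3375$. Let $\mathcal O$ be the CM order and $L$ its field of fractions. By the theory of complex multiplication, the image of $G_{KL}$ in $(\mathcal O/p)^\times$ has index at most $8$, so it contains a non-scalar element. Hence $C$ is an $\mathcal O$-submodule, and $p$ splits in $L$. An automorphism not fixing $L$ interchanges the two such submodules, so $K=L$. Conversely, if $p$ splits in $L$, both submodules are defined over $L$. There are $2$, $3$, $6$ values of $\lambda$ above these $j$-invariants, all in $L$, and this gives the table.
\end{proof}

\section{The Case $p\not\equiv1\pmod{12}$}

We recall the $p$-adic uniformization of $J=J_0(p)$; see \cite{MD} and \cite[\S3]{Rib}. Let $S$ be the set of supersingular $j$-invariants in characteristic $p$. The character group of the toric reduction of $J$ is the group $\cP$ of degree zero elements $\nu=\sum\nu_s[s]$ of $\Z[S]$. The group $J(\C_p)$ is the quotient of $\mathrm{Hom}(\cP,\C_p^\times)$ by a lattice. The points reducing to the identity component correspond bijectively to the unit-valued homomorphisms.

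Over $\C_p$, the curve $X_0(p)$ consists of two affinoids $Z_\infty$, $Z_0$ joined by annuli $A_s$ for $s\in S$. Fix $s_0\in S\cap\F_p$. The region $U=Z_\infty\cup A_{s_0}\cup Z_0$ is simply connected and stable under $w_p$. It carries invertible functions $\vartheta_\nu$ such that a degree zero divisor $\delta$ on $U$ is represented by $\nu\mapsto\vartheta_\nu(\delta)$. Up to constant factors:
\begin{itemize}
\item $\vartheta_\nu$ is a unit on each affinoid, and on $Z_\infty$ it reduces to $\prod(j-s)^{\nu_s}$;
\item on $A_{s_0}$, with coordinate $t$, it is $t^{\nu_{s_0}}$ times a function with values in $1+\fm$;
\item $\vartheta_\nu\circ w_p=\vartheta_{w_p\nu}$.
\end{itemize}

Let $\TT$ be the Hecke algebra and $I$ the annihilator of the newforms of rank zero. Then $w_p=-1$ on $\cP[I]$. For an imaginary quadratic order of discriminant $d$ and conductor prime to $p$, in which $p$ is inert or ramified, put $e_d=\sum_s h_s(d)[s]$. Here $h_s(d)$ counts the optimal embeddings of the order in the endomorphism ring of $s$, up to conjugation by units. We use the following consequence of Gross's work \cite{Gr87}; see \cite{Par} and \cite[\S4.1.2]{BPR}. \emph{Every element of $\cP$ that is a rational linear combination of the $e_d$ lies in $\cP[I]$.}

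The next lemma is close to results of Emerton \cite{Eme}.

\begin{lemma}\label{lem:torus}
If $\delta\in J(\Q)$ reduces to the identity component at $p$, then its homomorphism is trivial on $\cP[I]$.
\end{lemma}
\begin{proof}
Let $B=IJ$, so that $(J/B)(\Q)$ is finite. Write $J^0(\Q)$ and $B^0(\Q)$ for the points reducing to the identity components at $p$. We claim that the finite $\TT$-module $M=J^0(\Q)/B^0(\Q)$ is a $p$-group. Let $\fn$ be a maximal ideal of residue characteristic $\ell\ne p$.

If $\fn$ is Eisenstein, then by \cite{Ma77} the group $J(\Q)\otimes_\TT\TT_\fn$ is finite, and the torsion of $J(\Q)$ injects into the component group. So $M_\fn=0$.

Otherwise the residual representation at $\fn$ is irreducible, so $(J/B)(\Q)$ has no $\fn$-torsion. This representation is ramified at $p$, by \cite{Rib} for odd $\ell$ and by \cite{Tate} for $\ell=2$. It thus contains a transvection, and is absolutely irreducible. By \cite{Car}, Galois generates an algebra $M_2(\TT_\fn)$ of endomorphisms of the $\fn$-adic Tate module. Inertia at $p$ acts through a generator $1+R$, where $R^2=0$ and $R\not\equiv0\pmod\fn$. So $R$ is conjugate to $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, and its kernel on $B[\fn^\infty]$ equals its image. The inertia invariants of $B[\fn^\infty]$ are therefore divisible, which means that the component group of $B$ has no $\fn$-part. Again $M_\fn=0$, proving the claim.

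Hence some $p^n\delta$ lies in $B^0(\Q)$. Its homomorphism factors through the character group of $B$, in which $\cP[I]$ has image zero. The values of $\delta$ lie in an unramified extension of $\Q_p$, which has no $p$-th root of unity other than $1$. The lemma follows.
\end{proof}

\begin{prop}\label{prop:p}
If $p\not\equiv1\pmod{12}$ then $x_0=y_0$. In particular $E$ is isogenous to $E^\sigma$.
\end{prop}
\begin{proof}
We use Lemma~\ref{lem:sig}. If $p$ splits, we may embed $K$ so that $x_0,y_0\in Z_\infty$ and $x_0^\sigma\in Z_0$. If $p$ ramifies, let $s_0$ be the reduction of $j$. As $k_\fp/e_\fp=1/2$, the points $x_0,x_0^\sigma,y_0$ lie on the middle circle of $A_{s_0}$. In both cases $\delta=x_0+x_0^\sigma-\infty-0$ has $|\vartheta_\nu(\delta)|=1$ for all $\nu$. For $\nu\in\cP[I]$ the function $\vartheta_\nu\cdot(\vartheta_\nu\circ w_p)$ is constant, so Lemma~\ref{lem:torus} gives
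\[
\vartheta_\nu(x_0)=\vartheta_\nu(y_0).
\]

The discriminants $-3,-12$ show that $[54000]-[0]\in\cP[I]$ if $p\equiv2\pmod3$. The discriminants $-4,-16$ show that $[287496]-[1728]\in\cP[I]$ if $p\equiv3\pmod4$. These elements are non-zero for $p>7$. The corresponding $\vartheta_\nu$ reduces to a function of degree one, so it is injective on $Z_\infty$. This settles the split case.

In the ramified case it suffices to find $\nu\in\cP[I]$ with $\nu_{s_0}=\pm1$, for then $\vartheta_\nu$ is injective on $A_{s_0}$. If $s_0\in\{0,1728\}$ we have just done so. For $s\notin\{0,1728\}$ the only possible endomorphisms of degree $p$ are $\pm$Frobenius, so $h_s(-p)\in\{0,2\}$. Full $2$-torsion over $\F_p$ gives $h_{s_0}(-p)=2$. We obtain $\nu$ from $\frac12e_{-p}$ by removing any term in $[0]$ and adjusting the coefficient of $[1728]$, using $e_{-3}$ and $e_{-4}$.
\end{proof}

\section{The Case $p\equiv1\pmod{12}$}

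\begin{prop}\label{prop:2}
If $p\equiv1\pmod{12}$ then $E$ is isogenous to $E^\sigma$.
\end{prop}

Suppose not. Then $E$ does not have CM. We work in $\C_2$, and write $W$ for the Witt vectors of $\overline\F_2$. Let $f$ be the form of Section~\ref{sec:form}. By Proposition~\ref{prop:f}, $I_f$ is invariant under $w_2$, and
\begin{equation}\label{eq:three}
I_f(x_i)=I_f(y_i)\qquad(i=1,2,3).
\end{equation}
We shall derive a contradiction for each type in Proposition~\ref{prop:types}.

\begin{lemma}\label{lem:series}
Let $u=1+u_1\xi+u_2\xi^2+\cdots$ converge and have no zero on the disc $v(\xi)>0$.
\begin{enumerate}
\item[(a)] Let $F=\int_0^\xi u\,d\xi$. If $\xi\ne\xi'$ have valuation at least $1$ and $F(\xi)=F(\xi')$, then $u_1(\xi-\xi')/2\equiv1\pmod\fm$.
\item[(b)] Let $F=\int_0^\xi\xi^3u\,d\xi$. Then $v(F(\xi))=4v(\xi)-2$ for $v(\xi)\ge1$. If $v(u_1)=1$, and $\xi\ne\xi'$ lie in $2W$ with $F(\xi)=F(\xi')$, then
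\[
\frac{\xi'}{\xi}\equiv1\quad\text{and}\quad\frac{\xi+\xi'}{2u_1\xi^2}\equiv1\pmod\fm .
\]
In particular $F(m\xi)\ne F(m\xi')$ for $m=2$ and for $m=\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The $u_n$ are integral, because $u$ has no zero. For (a), expansion about $\xi'$ gives $(F(\xi)-F(\xi'))/(\xi-\xi')\equiv1+u_1(\xi-\xi')/2\pmod\fm$.

For (b), we have $F(\xi)\in\frac14\xi^4(1+\fm)$ when $v(\xi)\ge1$. So $b=\xi'/\xi$ lies in $1+2W$. Put $c_n=(1-b^n)/n$ and $u_0=1$. Then $v(c_n)\ge1$ and
\[
\sum_{n\ge4}u_{n-4}c_n\xi^n=0 .
\]
If $b\not\equiv\pm1\pmod4$ then $v(c_4)=1$. If $b\equiv1\pmod4$ then all $c_n$ have the same valuation. Either way the first term dominates, which is impossible. So $b\equiv-1\pmod4$. Now $c_n\in(1+b)(1+\fm)$ for even $n$, and $c_n\in2(1+\fm)$ for odd $n$. Up to factors in $1+\fm$, the even terms sum to $(1+b)\xi^4$ and the odd terms to $2u_1\xi^5$. This proves the second congruence. It cannot hold for both $(\xi,\xi')$ and $(m\xi,m\xi')$.
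\end{proof}

\subsection{Type (A)}
The reduction $\bar E$ has $j=1$, and its endomorphism ring is $\Z[(1+\sqrt{-7})/2]$, generated by Frobenius. So $C$ reduces to $\ker\pi$, where $\pi\bar\pi=p$. By (A), Frobenius acts on the order $p$ subgroups of $x$ and $y$ by the same scalar up to sign. Its eigenvalues on $\ker\pi$ and $\ker\bar\pi$ have distinct squares. Hence $x_0$ and $y_0$ lie in the same residue disc.

Let $E_T$ be the lift of $\bar E$ with Serre--Tate parameter $T\in1+\fm$. Let $P(T)\in X_0(2p)$ be the point given by the \'etale $2$-isogeny $E_{T^2}\to E_T$ and the lift of $\ker\pi$. Write $E=E_{t^2}$. The $x_i$ are then $P(t)$, $P(-t)$, $w_2P(t^2)$ in some order.

The curve $E_t$ has $j$-invariant in $1+2\Z_2$. So do $E_1$ and $E_{-1}$, whose invariants $-3375$ and $16581375$ represent both classes modulo $4$. Since $j$ and $T$ are both coordinates on the deformation space over $W$, we have $t\in\pm1+4W$. Choose the sign so that $t\in1+4W$, and define $t'$ from $y$ in the same way. Neither equals $1$, and by our assumption $\{t,t^2\}$ and $\{t',t'^2\}$ are disjoint. Put $G(T)=\int_{P(1)}^{P(T)}f$. By \eqref{eq:three} we have an equality of multisets
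\begin{equation}\label{eq:multi}
\{G(t),G(t^2),G(-t)\}=\{G(t'),G(t'^2),G(-t')\}.
\end{equation}

If $f$ has no zero on the disc, then $G$ is injective on $1+4W$ by Lemma~\ref{lem:series}(a). But \eqref{eq:multi} matches one of $G(t),G(t^2)$ with one of $G(t'),G(t'^2)$, a contradiction.

So $f$ has a zero, and $\pi\equiv\pm1\pmod3$ by Lemma~\ref{lem:zeros}. Lift the disc to $\cY$. There $z$ and $z^3-1$ are units, and the Hesse parameter of $E_T$ is $(4-z^3)/3z^2\equiv z\pmod2$. Thus $z=z(T)$ lies in $W[[T-1]]$ and has unit derivative. By Serre--Tate theory $z'=z(T^\kappa)$, where $\kappa=(\pi/\bar\pi)^{\pm1}\in\Z_2^\times$. Here $\kappa\equiv p\equiv1\pmod4$. Put $h=\kappa-1\neq0$. After scaling $f$, formula \eqref{eq:square} gives
\[
f=(T^h-1)^3\,V(T)\,\frac{dT}T,
\]
where $V$ has no zero on the disc, has coefficients in $W[1/2]$, and satisfies $V(1)=1$. Hence $V\in W[[T-1]]$.

Apply \eqref{eq:u1} to the parameter $\log T$. Then $b_1$ is a unit, $2b_2\in W$, and $D'(b_0)/D(b_0)\equiv b_0^2/(b_0^3-1)\pmod 2$ is a unit. As $v(1+\kappa)=1$, the coefficient \eqref{eq:u1} is a unit. It equals $3h/2+V'(1)$, so $V'(1)$ is a unit. In the parameter $\xi=\frac12\log T$ on the disc $v(T-1)>1$, we get $f=16h^3\xi^3u\,d\xi$, with $u$ as in Lemma~\ref{lem:series} and $v(u_1)=1$. For $T\in1+4W$ it follows that
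\begin{equation}\label{eq:val}
v(G(T))=3v(h)+4v(T-1)-2\ \ge\ 3v(h)+6 .
\end{equation}
The same estimate holds for $G(-T)-G(-1)$, because $(-T)^h=T^h$.

To evaluate $G(-1)$, note that for integers $n\ge0$,
\[
\int_1^{-1}(T^h-1)^3T^n\frac{dT}T=
\begin{cases}
\dfrac{12h^3}{n(n+h)(n+2h)(n+3h)}&\text{if $n$ is odd},\\[2ex]
0&\text{if $n$ is even}.
\end{cases}
\]
This is $4h^3n$ modulo $8h^3$. By linearity and continuity, $G(-1)\equiv4h^3V'(1)\pmod{8h^3}$. So $G(-t)$ and $G(-t')$ have valuation $3v(h)+2$. Ordering both sides of \eqref{eq:multi} by valuation, and using \eqref{eq:val}, gives $G(t)=G(t')$ and $G(t^2)=G(t'^2)$. This contradicts Lemma~\ref{lem:series}(b) with $m=2$.

\subsection{The supersingular annulus}
Now let $\bar E$ be the supersingular curve over $\overline\F_2$. Its deformation space is the disc $v(\mu)>0$, whose preimage in the $z$-line is the annulus $0<v(z)<1$. Above this annulus $\cY$ splits into $p+1$ copies, or \emph{sheets}, indexed by the subgroups $\bar C\subset\bar E$ of order $p$. The group $A_4=\mathrm{Aut}(\bar E)/\{\pm1\}$ acts on both $z$ and $\bar C$. The subgroup through which inertia acts on $x$ preserves the sheet of $x$.

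We need Gross's theorem on quasi-canonical liftings \cite[\S5]{Gr86}. Consider a deformation of $\bar E$ whose formal group has as endomorphism ring the order of conductor $2^n$, with $n\ge1$, in a quadratic extension of $\Q_2$. Then
\begin{equation}\label{eq:gross}
v(\mu)=\frac1{3\cdot2^{n-1}}\quad\text{or}\quad v(\mu)=\frac1{2^{n+1}},
\end{equation}
according as the extension is unramified or ramified.

\subsection{Type (B)}
Choose the level $3$ structures of $x$ and $y$ so that inertia acts by powers of $z\mapsto\omega z$. For each of them $\bar C$ is then an eigenline of the automorphism of order $3$ that lifts to the curve $\mu=0$.

The two eigenlines can be told apart as follows. Take the automorphism of $(\bar E,\bar C)$ that acts on $\bar C$ by a fixed primitive cube root of unity in $\F_p$, and record its action on the tangent space. This element of $\F_4$ is inverted by $\sigma$, and also by $w_p$. So $x$ and $y$ lie on the same sheet. Write $\bar C=\ker\pi$, with $\pi\in\Z[\omega]$ and $\pi\equiv1\pmod3$.

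For each cube root $b_0$ of $-2$, consider the disc $z=b_0(1+s)$, $v(s)>0$, on this sheet. The function
\[
\xi=\frac{\mu}{b_0^2}=s+\frac{s^3}{3(1+s)}
\]
is a coordinate on it. The map $z\mapsto\omega z$ permutes the three discs and preserves $\xi$, so $I_f$ is the same function of $\xi$ on each.

Since $v(\mu)>2/3$, each disc contains one $z_i$. Inertia fixes $z_i^3$, so $z_i/b_0\in1+2W$. The coordinates $\xi_i$ of the $x_i$ therefore lie in $2W$, and form an orbit under multiplication by $\omega$. The same holds for the coordinates $\xi_i'$ of the $y_i$. By our assumption $\xi_i\ne\xi_i'$ for all $i$.

At a zero of $f$ on this sheet, the endomorphism of Lemma~\ref{lem:zeros} reduces to $\pm\pi$. By \eqref{eq:gross}, the only possible zero on our discs is $\xi=0$. If this is not a zero, then \eqref{eq:three} and Lemma~\ref{lem:series}(a) give $u_1(\xi_i-\xi_i')/2\equiv1$ for each $i$. Summing gives $0\equiv3\pmod\fm$, which is false.

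If it is a zero, then $\pi$ preserves a subgroup of order $2$, so $\pi\equiv1\pmod2$. Together with $p\equiv1\pmod4$ this gives $\pi\equiv\bar\pi\pmod4$, so $\kappa\equiv1\pmod4$. The parameter of the $p$-isogenous curve is $\kappa\mu+O(\mu^4)$, since the correspondence commutes with $\mu\mapsto\omega\mu$. Thus \eqref{eq:u1} applies, with $b_1=b_0$, $b_2=0$ and $b_0D'(b_0)/D(b_0)=2$. It gives $u_1=-(1+\kappa)$, of valuation $1$. By Lemma~\ref{lem:series}(b), $\xi_i'/\xi_i\equiv1$ for each $i$. So $(\omega\xi_1,\omega\xi_1')$ is one of the pairs $(\xi_i,\xi_i')$. This contradicts the same lemma with $m=\omega$.

\subsection{Type (C)}
Choose the level $3$ structures so that inertia acts through $\iota$. The fixed points $z=1\pm\sqrt3$ of $\iota$ have $j=1728$, and $\iota$ comes from the automorphism $i$ of these curves. So $\bar C$ is an eigenline of $i$. The other involutions of $A_4$ commute with $\iota$ and interchange the two eigenlines. We may therefore put $x$ and $y$ on the same sheet. As $p\equiv1\pmod3$, we can write $\bar C=\ker\pi$ with $\pi\in\Z[i]$ and $\pi\equiv1\pmod3$. Number the subgroups so that $v(z_1)=1/2$. The same then holds for $y$, since $\sigma$ and $w_p$ preserve the middle circles of the sheets.

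The rotation of order $4$ in $S_4$ with fixed points $1\pm\sqrt3$ lifts $w_2$. It preserves our sheet, because at these points the $2$-isogeny is $1+i$, which preserves $\ker\pi$. The quotient by $\iota$ has coordinate
\[
B=z-1+\frac3{z-1}=\frac{z^2-2z+4}{z-1},\qquad v(B)=2v(z).
\]
On it the rotation is the involution fixing $\pm2\sqrt3$, namely $B\mapsto12/B$. Thus the map from the annulus $1/4<v(z)<3/4$ to $X_0(2p)/w_2$ factors through its quotient by the rotation, which is the disc
\[
v(Z)>1/2,\qquad Z=B+12/B .
\]

On this annulus $v(\mu)>1/4$. At a zero of $f$ the endomorphism $\pi$ lifts, and then by \eqref{eq:gross} so does $i$. Thus $\mu=1\pm\sqrt3$. The only root of \eqref{eq:cubic} in the annulus is then $z=1\pm\sqrt3$, since the others have valuation $1/4$. At these points $f$ vanishes to order $3$, while $z\mapsto Z$ has ramification index $4$. So $f$ descends to a differential with no zero on the disc.

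We next show that $v(Z)\ge2$ at $x_1$. Put $b=B(z_1)/2$. This is a unit fixed by inertia, and $b\equiv z_1^2/2\pmod\fm$. Let $g$ lie in the decomposition group of $K$ at $2$. Then $g(z_1)$ is another parameter of $(E,C_1)$, so $g(z_1)=\gamma(z_1)$ for some $\gamma\in A_4$. Inertia is normal and $\iota$ is defined over $\Q$, so inertia acts on $g(z_1)$ through $\iota$ too. As $E$ has no CM, the stabilizer of $z_1$ in $A_4$ is trivial. Hence $\gamma$ commutes with $\iota$, so it is trivial or one of the three involutions. For these, $\gamma(z_1)/z_1\equiv1\pmod\fm$. The residue of $b$ therefore lies in $\F_2$. It follows that $v(b-1)\ge1/2$, and $Z=2(b^2+3)/b$ has valuation at least $2$.

The same holds at $y_1$. By \eqref{eq:three} and Lemma~\ref{lem:series}(a), with $\xi=Z/\sqrt2$, the two values of $Z$ are equal. So $y_1$ is $x_1$ or $w_2x_1$, contrary to our assumption. This completes the proof of Proposition~\ref{prop:2}. \qed

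\section{Proof of Main Theorem}\label{sec:main}

Propositions~\ref{prop:p} and~\ref{prop:2} show that $E$ is always isogenous to $E^\sigma$. Theorem~\ref{thm:4p} now follows from Proposition~\ref{prop:list}.

At each of the following levels, every quadratic point is known to be a cusp or a CM point, and every rational point is a cusp \cite{Ken}.
\[
\begin{array}{ll}
42,\ 44,\ 52,\ 54,\ 56,\ 64,\ 72&\text{\cite{OS}}\\
60,\ 92&\text{\cite{NV}}\\
68,\ 76,\ 80,\ 98,\ 100&\text{\cite{AKMNOV}}\\
70,\ 96&\text{\cite{NN}}
\end{array}
\]
With Theorem~\ref{thm:4p}, this covers $4p$ for every prime $p\ge11$. Degeneracy maps send non-cuspidal non-CM points to points of the same kind. So it remains to consider $N=4m$, where $m>12$ has no prime factor above $7$. If $7\mid m$, then $N$ is divisible by $56$, $42$, $70$ or $98$. If $7\nmid m$ and $5\mid m$, it is divisible by $80$, $60$ or $100$. Otherwise it is divisible by $64$, $96$, $72$ or $54$. Thus for $N=44$ and for $N>48$ all quadratic points are cusps or CM points.

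For the other multiples of $4$, the curve $X_0(N)$ has genus at most $1$, or is hyperelliptic ($N=28,40,48$). Having a rational cusp, it admits a degree $2$ map to $\mathbb P^1$ over $\Q$. It therefore has infinitely many quadratic points, of which only finitely many are cusps or CM points. This proves the Main Theorem. Corollary~\ref{cor:irr} is the case $N=4p$. \qed

\section{Table}\label{sec:table}

The table lists the non-cuspidal quadratic points on $X_0(4p)$ for primes $p\ge29$. In each row $E$ is the curve with full $2$-torsion, the $C_i$ are numbered in any order, and $C$ is the kernel of either prime of $K$ above $p$. The last column gives the usual $j$-invariants of the points, namely $j(E/C_1)$. Conjugate points are counted separately.

\begin{center}
\begin{tabular}{ccccc}
\hline
Condition on $p$&$K$&$j(E)$&Points&$j$-invariants\\ \hline
$p\equiv1\pmod3$&$\Q(\sqrt{-3})$&$0$&$4$&$54000$\\
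$p\equiv1\pmod4$&$\Q(\sqrt{-1})$&$1728$&$6$&$1728,\ 287496$\\
$p\equiv1,2,4\pmod7$&$\Q(\sqrt{-7})$&$-3375$&$12$&$-3375,\ 16581375$\\ \hline
\end{tabular}
\end{center}

\medskip\noindent
For $p=11$ and $p=13$, the same rule reproduces the points on $X_0(44)$ and $X_0(52)$ found in \cite{OS}.

\end{document}
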